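# The distortion of torus knots and their connected sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** For coprime $2\le p<q$ and every knot $J$, we prove that the distortion of $T_{p,q}\#J$ is at least a constant times $\max\{p,\ q/(p\log q)\}$. We also construct embeddings of $T_{p,q}$ with distortion $O(q/\log(2q/p))$. In particular, the distortion of $T_{2,q}$ has order exactly $q/\log q$. It was previously not known to be unbounded.

## 1. Introduction

The *distortion* of a rectifiable simple closed curve $\beta\subset\mathbb R^3$ is
$$\delta(\beta)=\sup_{x\ne y\in\beta}\frac{d_\beta(x,y)}{|x-y|},$$
where $d_\beta$ is arclength distance. For a tame knot type $K$, $\delta(K)$ is the infimum over its rectifiable representatives. Throughout, $2\le p<q$ are coprime, and $c,C$ are positive absolute constants that may change from line to line.

### Previous results

- Pardon [Pa] proved $\delta(T_{p,q})\ge p/160$, answering a question of Gromov [Gr]. He noted the upper bound $C\min\{|xp|+|yq|:xp+yq=1\}$, which can be of order $pq$. He predicted that $\delta(T_{2,q})\to\infty$.
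- Studer [St] proved $\delta(T_{2,q})\le 7q/\log q$ for $q\ge50$, and asked whether $q/\log q$ is the true order.
- Vasudevan [Va] proved $\delta(T_{p,p+1}\#J)\ge cp$ for every knot $J$. That paper notes that its method loses an arithmetic factor for general $(p,q)$, and records $\delta(T_{2,q})\to\infty$ as open.

The lower bounds in [Pa], [Va] and Gromov–Guth [GG] go through conformal length, which is bounded on the family $T_{2,q}$. The bridge-distance bound of [BCTT] is also bounded on this family.

### New results

**Theorem 1.** For all coprime $2\le p<q$ and every tame knot $J$,
$$\delta(T_{p,q}\#J)\ \ge\ c\,\max\Big\{p,\ \frac{q}{p\,\log(2+q/p^2)}\Big\}.$$

**Theorem 2.** For all coprime $2\le p<q$,
$$\delta(T_{p,q})\le \frac{Cq}{\log(2q/p)}.$$

These theorems have the following immediate consequences.

1. We have $cq/\log q\le\delta(T_{2,q})\le Cq/\log q$. This confirms Pardon's prediction and answers Studer's question on the order of growth.
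2. For every fixed $p$, $\delta(T_{p,q})$ has order $q/\log q$. The lower bound survives connected sum with any knot.
3. We have $\delta(T_{p,q}\#J)\ge c\max\{p,\sqrt q\}$. This extends Vasudevan's theorem to all torus knots. It also shows that only finitely many torus knots are summands of knots of distortion at most a given number.
4. When $q/p$ is bounded, $\delta(T_{p,q})$ has order $p$.

Our bounds do not match when $p$ and $q/p$ both tend to infinity, and we do not determine the asymptotic constant for $T_{2,q}$.

We prove the lower bound for satellites.

**Theorem 3.** Let $K$ be a PL knot in the interior of a PL solid torus $V\subset S^3$ with core $T_{p,q}$, and suppose $K$ has winding number $w\ge1$ in $V$. Let $\beta$ be a rectifiable representative of $K$ with $D=\delta(\beta)<\infty$.

(a) If $w=1$, then $p\le288D$.

(b) For every $w\geq 1$, we have $q\le C\,pD\log(2+D/p)$.

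*Theorem 3 implies Theorem 1.* Tying $J$ locally into the core of $V$ gives $T_{p,q}\#J$ with $w=1$. Put $x=D/p$ and $y=q/p^2$. Part (b) says $y\le Cx\log(2+x)$. Considering $x\ge y$ and $x<y$ separately gives $x\ge cy/\log(2+y)$. Combine this with (a). ∎

### Method

Let $Z$ be the solid torus in the exterior of $T_{p,q}$ that contains the exceptional fibre of order $q$. We subdivide space into boxes, and put $\partial Z$ in efficient position at all scales at once (§4). Suppose a union $W$ of box walls meets every homologically nontrivial loop of $Z$. Then $W$ contains a surface dual mod 2 to the core of $Z$, and estimating its Euler characteristic shows that $W$ has complexity at least $cq/p$ (§5). On the other hand, the distortion bound gives a short loop linking $Z$. Subdividing only near this loop produces such a $W$ with complexity $O(D)$ at each of $O(\log(2+D/p))$ scales (§6).

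Cutting boxes along planes chosen by averaging comes from [Pa]. Section 3 rests on ideas of Rost and Zieschang [RZ]; compare Izmestiev's use of meridional subgroups in [Iz]. Section 4 adapts Kneser–Haken normalization. Lemma 8 is a weak form of a theorem of Bredon and Wood [BW], and one-sided surfaces were used to bound triangulation complexity in [JRT]. Theorem 2 develops Studer's logarithmic spiral. All the lemmas we need are proved below.

## 2. Setup

### 2.1. Topology

By the Moise–Bing approximation theorem ([Bi, Theorem 8], used as in [Pa, §2.4]), the homeomorphism carrying $K$ to $\beta$ can be taken PL off $K$. So we regard $V$ as a solid torus with PL boundary that contains $\beta$ in its interior. The curve $\beta$ is never moved or approximated. All surfaces are PL.

Let $E=S^3\setminus\operatorname{int}V$. We use the following standard facts.

The manifolds $S^3\setminus\beta$ and $E$ are irreducible. The torus $\partial V$ is incompressible in $S^3\setminus\beta$, since $T_{p,q}$ is knotted and $w\ne0$.

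The manifold $E$ is Seifert fibred over a disk with two cone points. The orbifold group is
$$\Gamma=\langle x,y\mid x^p=y^q=1\rangle .$$
The meridian of $V$ maps to $\mu=xy$, which has infinite order and normally generates $\Gamma$. A regular fibre on $\partial V$ is a longitude of $V$.

Let $A\subset E$ be the vertical annulus over an arc separating the cone points, and let $h$ be its core. An arc in $A$ is *spanning* if it joins the two boundary circles. The annulus $A$ is $\pi_1$-injective. No spanning arc is homotopic in $E$, relative to its endpoints, into $\partial E$, because $x\notin\langle\mu\rangle$.

The annulus $A$ cuts $E$ into two solid tori. Let $Z$ be the one containing the exceptional fibre of order $q$. Then $X=S^3\setminus\operatorname{int}Z$ is also a solid torus. Let $\mathbf m,\mathbf l\subset\partial Z$ be the meridians of $Z$ and $X$ respectively. With suitable orientations,
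$$[h]=q\,\mathbf l+p\,\mathbf m\in H_1(\partial Z),\qquad [\beta]=pw\in H_1(X)=\mathbb Z .$$
Disjoint loops $\ell\subset Z$ and $\lambda\subset X$ satisfy
$$\operatorname{lk}(\ell,\lambda)=\pm[\ell][\lambda],\tag{1}$$
where the classes are taken in $H_1(Z)=\mathbb Z$ and $H_1(X)=\mathbb Z$.

Let $G=\pi_1(S^3\setminus\beta)$, and form the amalgam $\Gamma_w=\Gamma*_{\mu=\nu^w}\langle\nu\rangle$, in which $\nu$ has infinite order. The group $H_1(V\setminus\beta)$ is freely generated by a meridian of $\beta$ and a regular fibre on $\partial V$. Send these to $\nu$ and $1$. On $\partial V$ this agrees with $\pi_1(E)\to\Gamma$, so we obtain a surjection
$$\rho:G\to\Gamma_w .$$
It sends meridians of $\beta$ to conjugates of $\nu$, and loops in $Z$ to elements of finite order. Note that $\Gamma_1=\Gamma$.

### 2.2. Boxes

The definition of distortion gives, for every Borel set $Y$,
$$\operatorname{len}(\beta\cap Y)\le2D\operatorname{diam}Y.\tag{2}$$

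Put $s_j=2^{-j}$. Normalize so that $0\in\beta$ and $\operatorname{len}\beta=s_{10}$. We construct successively finer partitions of $Q_0=[-1,1]^3$ into closed axis-parallel boxes. Boxes of *level $j$* will have all sides in $[s_j,3s_j]$, and hence diameter less than $6s_j$. The only box of level $0$ is $Q_0$.

Subdivide each level-$j$ box $Q$ as follows. While some current piece has a side longer than $3s_{j+1}$, cut that piece in two by a rectangle perpendicular to that side, through its middle third. We call these rectangles *cuts*. The process yields at most $216$ boxes of level $j+1$, the *children* of $Q$.

For a coordinate $x_i$ we have $\int|\beta\cap Q\cap\{x_i=t\}|\,dt\le\operatorname{len}(\beta\cap Q)$. So a positive-measure set of positions for each cut $P$ satisfies
$$|\beta\cap P|\le\operatorname{len}(\beta\cap Q)/s_{j+1}\le24D.\tag{3}$$
Choose such a position so that $\partial P$ misses $\beta$ and $P$ is not coplanar with an earlier cut. Every box $Q'$ in the construction, including the intermediate pieces, then satisfies
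$$|\beta\cap\partial Q'|\le144D.\tag{4}$$

Since $\beta$ is locally flat, a Lebesgue number argument gives a level $M\ge11$ with the following property:
$$\text{every loop in }Q\setminus\beta,\text{ for }Q\text{ of level }M,\text{ is conjugate in }G\text{ to a power of a meridian.}\tag{5}$$
We stop the subdivision at level $M$. The boxes depend only on $\beta$, and not on the positions of $V$ and $A$.

At a point of $\operatorname{int}Q_0$ at most three cuts meet, and they are mutually perpendicular. The earliest contains the point in its interior. Each later one bisects one of the local regions left by the earlier ones. Hence
$$\text{the link of such a point in the union of the cuts is a circle, a theta graph, or }K_4.\tag{6}$$

## 3. Proof of Theorem 3(a)

**Lemma 4** (cf. [RZ]).

(i) A proper subgroup $H<\Gamma$ generated by conjugates of $\mu$ is freely generated by conjugates of $\mu$.

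(ii) The group $\Gamma$ cannot be generated by fewer than $p$ conjugates of $\mu$.

*Proof.* (i) Realize $\Gamma$ as the Fuchsian triangle group $(p,q,\infty)$, with cusp group $\langle\mu\rangle$. In the orbifold $\mathbb H^2/H$, fill in every cusp whose group is a full conjugate of $\langle\mu\rangle$. The resulting orbifold $Y$ has trivial orbifold fundamental group.

If $Y$ were compact, then $H$ would have finite index and all its cusps would have been filled. Then $H$ would contain every conjugate of $\mu$, so $H=\Gamma$. Thus the underlying surface of $Y$ is noncompact and simply connected, so it is a plane. It has no cone points, since winding around a cone point would give a nontrivial cyclic quotient of the orbifold group. So $H$ is the fundamental group of a plane minus a closed discrete set, and is free on loops around the filled cusps.

(ii) We use Levelt's companion-matrix construction. Represent $x^{-1}$ on $\mathbb C^p$ by the companion matrix of $t^p-1$. Represent $y$ by the companion matrix of a monic degree-$p$ divisor of $1+t+\dots+t^{q-1}$ in $\mathbb C[t]$. These matrices differ in one column, so $\mu$ fixes a hyperplane pointwise. Fewer than $p$ conjugates of $\mu$ therefore have a common nonzero fixed vector. But $y$ has no nonzero fixed vector. ∎

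Now let $w=1$. For a box $Q$, let $H(Q)\le\Gamma$ be the image under $\rho$ of $\pi_1(\operatorname{int}Q\setminus\beta)$, which is defined up to conjugacy. Since $\operatorname{int}Q$ is simply connected and $\beta$ is tame, $\pi_1(\operatorname{int}Q\setminus\beta)$ is generated by meridians. Meridians of the same component of $\beta\cap\operatorname{int}Q$ are conjugate in this group.

Suppose $H(Q)\ne\Gamma$. Then $\beta\not\subset\operatorname{int}Q$, so by (4) there are at most $144D$ such components. The abelianization of $H(Q)$ therefore has rank at most $144D$. By Lemma 4(i), $H(Q)$ is generated by at most $144D$ conjugates of $\mu$.

We have $H(Q_0)=\Gamma$, whereas $H(Q)\ne\Gamma$ at level $M$ by (5). So some cut divides a box $Q$ with $H(Q)=\Gamma$ into two boxes $Q',Q''$ whose groups are proper. The open cut minus the finite set of its intersections with $\beta$ is connected. By van Kampen's theorem, with a base point on the cut, $H(Q')$ and $H(Q'')$ generate $\Gamma$. Lemma 4(ii) now gives $p\le288D$. ∎

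This argument uses distortion only through (2), so it also bounds conformal length from below by $cp$.

## 4. Efficient position at all scales

A *grid plane* is a plane containing a cut or a face of $Q_0$. A *grid line* is the intersection of two nonparallel grid planes. A compact surface is in *general position* if it lies in $\mathbb R^3$ and both it and its boundary are transverse to all strata of this finite arrangement.

Let $\mathcal E_j$ be the union of the edges of all level-$j$ boxes, together with the two rays
$$(-\infty,-1]\times\{(-1,-1)\}\quad\text{and}\quad[1,\infty)\times\{(1,1)\}.$$
Then $\mathcal E_0\subset\dots\subset\mathcal E_M$.

**Lemma 5.** We can isotope $\partial V$ in $S^3\setminus\beta$, and then properly isotope $A$ in the resulting $E$, so that both are in general position and the following hold.

(i) No disk in a grid plane, disjoint from $\beta$, meets $\partial V$ exactly in its boundary.

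(ii) Let $F$ be $\partial V$ or $A$. Let $F'$ be in general position and isotopic to $F$, in $S^3\setminus\beta$ or properly in $E$ respectively. Then there is no $j$ with $F'\cap\mathcal E_j\subsetneq F\cap\mathcal E_j$.

*Proof.* Call a path *monotone* if all three coordinates are nondecreasing along it. Every edge in $\mathcal E_j$ lies on a monotone path in $\mathcal E_j$ from $(-1,-1,-1)$ to $(1,1,1)$. This follows by induction over the cuts: the vertices of a new cut lie on old edges, and each side of the cut lies on a monotone path from its lowest vertex to its highest.

Adding the two rays, we obtain a finite family $\mathcal L_j$ of bi-infinite monotone paths with union $\mathcal E_j$. Let $\mathcal L_{M+1}$ be the family of all grid lines. Put
$$n_j(F)=\sum_{L\in\mathcal L_j}|F\cap L|\qquad(0\le j\le M+1).$$
Let $n_{M+2}(F)$ be the number of components of $F\cap\Pi$, summed over all grid planes $\Pi$.

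Choose $\partial V$ in its isotopy class to minimize $(n_0,\dots,n_{M+2})$ lexicographically. Then choose $A$ in $E$ to minimize $(n_0,\dots,n_M)$ lexicographically.

If $F'\cap\mathcal E_j\subsetneq F\cap\mathcal E_j$, then $n_i(F')\le n_i(F)$ for $i<j$ and $n_j(F')<n_j(F)$. This proves (ii).

For (i), let $F=\partial V$, and suppose $\Delta$ is such a disk in a grid plane $\Pi$. By incompressibility, $\partial\Delta$ bounds a disk in $F$. Enlarge that disk slightly to a disk $\Delta_1\subset F$ whose boundary lies in a plane $\Pi'$ parallel and very close to $\Pi$. Then $\partial\Delta_1$ bounds a disk $\Delta_2\subset\Pi'$ close to $\Delta$. The torus $F'=(F\setminus\Delta_1)\cup\Delta_2$ is embedded. By irreducibility and incompressibility, it is isotopic to $F$ in $S^3\setminus\beta$.

A path $L$ in any $\mathcal L_j$ meets $\Pi'$ at most once, by monotonicity. It meets the sphere $\Delta_1\cup\Delta_2$ an even number of times. Hence $|L\cap\Delta_2|\le|L\cap\Delta_1|$, and none of $n_0,\dots,n_{M+1}$ increases.

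If $\partial\Delta$ meets a grid line, that line lies in $\Pi$. It meets $\Delta_1$ and misses $\Delta_2$, so $n_{M+1}$ decreases. Otherwise $\Delta_2$ misses every grid plane, and $n_{M+2}$ decreases. Both cases contradict minimality. ∎

Fix $V$ and $A$ as in Lemma 5. This also fixes $Z$ and $X$.

### Regions in a facet

A *facet of level $j$* is a two-dimensional intersection $S=Q\cap Q'$ of two level-$j$ boxes. It is a rectangle with $S\cap\mathcal E_j=\partial S$. A *node* of $S$ is a point of $\partial S$ near which $\mathcal E_j$ is not a single straight segment. The corners of $S$ are nodes. Only boundedly many level-$j$ boxes meet $S$, so $S$ has at most $C$ nodes.

Call a component of $A\cap S$ *trivial* if it is either

- a circle bounding a disk in $E\cap S$, or
- an arc which, together with an arc of $\partial V\cap S$, bounds a disk in $E\cap S$.

Call these disks *trivial disks*. By Lemma 5(i), each trivial component has exactly one trivial disk. Trivial disks miss $\partial S$, and any two are nested or disjoint. Every component of $A\cap S$ inside a trivial disk is trivial. By §2.1, trivial circles bound disks in $A$, and trivial arcs are not spanning.

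Cut $S$ along $\partial V\cap S$. Then cut $E\cap S$ along the nontrivial components of $A\cap S$. Call the resulting pieces of $S$ its *regions*. They are surfaces with corners: $S$ starts with four corners, and each cut along an arc creates four more. In particular, an endpoint on $\partial V$ of an arc of $A\cap S$ creates corners only on the $E$ side.

For a surface $U$ with corners, define its *index* by
$$\iota(U)=\tfrac14\#\{\text{corners of }U\}-\chi(U).$$

**Lemma 6.** For every facet $S$,
$$\sum_{U\text{ a region of }S}\max\{\iota(U),0\}\le|\beta\cap S|+C.$$

*Proof.* Cutting along an arc or a circle preserves the total index, so $\sum_U\iota(U)=\iota(S)=0$. Every region has $\iota\ge-1$. It therefore suffices to show that every region of negative index contains a node or a point of $\beta$.

Let $S$ have level $j$. Suppose $U$ has negative index and contains neither. Then $U$ is a disk with at most three corners. Each side lies in $\partial S$, $\partial V$ or $A$, and the two sides at a corner are of different types.

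A disk with no corners is excluded by Lemma 5(i), or because its boundary would be a trivial circle. A bigon with sides in $A$ and $\partial V$ is excluded because its side in $A$ would be a trivial arc. If $U$ is a bigon with sides in $\partial S$ and $\partial V$, push $\partial V$ across $U$. This removes two points of $\partial V\cap\mathcal E_j$ and adds none, contradicting Lemma 5(ii).

In the remaining cases $U$ has one side $a\subset A$, one side in $\partial S$, and possibly a third side in $\partial V$. Any other component of $A\cap U$ is a circle, or an arc with both ends on the third side.

If there is such a component, take an innermost one. It cuts off a disk $\Delta\subset\operatorname{int}S$ whose interior misses $A$. It also cuts off a disk from $A$. Replace the latter disk by $\Delta$, pushed slightly off $S$. Since $E$ is irreducible with incompressible boundary, the new annulus $A'$ is properly isotopic to $A$.

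We have $A'\cap\mathcal E_j\subset A\cap\mathcal E_j$, so equality holds by Lemma 5(ii). The replacement only deletes whole components of $A\cap S$. Thus $a$ survives, since it has an endpoint on $\mathcal E_j$.

Repeating this, we obtain an annulus $A''$ isotopic to $A$, with $A''\cap\mathcal E_j=A\cap\mathcal E_j$ and $A''\cap U=a$. Push $A''$ across $U$, sliding its boundary along $\partial V$ if $U$ is a triangle. This removes one or two points of intersection with $\mathcal E_j$ and adds none. That contradicts Lemma 5(ii). ∎

## 5. Walls that cut $Z$ must be complicated

Call a loop *essential* if it lies in $Z$ and is nonzero in $H_1(Z)$.

**Proposition 7.** Let $W\subset\operatorname{int}Q_0$ be a union of $f$ facets, possibly of different levels, such that the relative interior of each is disjoint from the others. If $W$ meets every essential loop, then
$$q\le2p\,\big(1+|\beta\cap W|+Cf\big).$$

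We first bound the boundary slope of a surface in a solid torus.

**Lemma 8** (cf. [BW]). Let $R\subset Z$ be a compact connected properly embedded surface, possibly nonorientable. Suppose $\partial R$ is a single curve of class $a\mathbf l+b\mathbf m$ with $b$ odd. Then $|a/b|\le2(1-\chi(R))$.

*Proof.* We induct on the nonnegative integer $1-\chi(R)$. There is nothing to prove if $a=0$. Otherwise, choose a meridian disk $\Delta$ transverse to $R$, such that $\partial\Delta$ meets $\partial R$ in $|a|$ points, all of the same sign.

Remove the circles of $R\cap\Delta$ by surgery along innermost disks in $\Delta$, discarding any closed component that arises. This preserves $\partial R$ and does not decrease $\chi(R)$.

Now boundary-compress $R$ along an outermost disk in $\Delta$. The result $R'$ has $\chi(R')=\chi(R)+1$. Its boundary is obtained from $\partial R$ by surgery along a band joining opposite sides of $\partial R$. So $\partial R'$ is a single curve, and $R'$ is connected. (In particular, this case cannot occur when $\chi(R)=1$.)

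The class $a'\mathbf l+b'\mathbf m$ of $\partial R'$ agrees with that of $\partial R$ mod 2, so $b'$ is odd. The curve $\partial R'$ meets a parallel copy of $\partial R$ twice. Hence
$$\Big|\frac ab-\frac{a'}{b'}\Big|\le\frac2{|bb'|}\le2,$$
and the induction hypothesis finishes the proof. ∎

*Proof of Proposition 7.*

**Step 1: a surface in $W$.** A *tile* is a component of $Z\cap S$, where $S$ is one of the $f$ facets. Its corners are the corners of $S$, the points of $\partial Z\cap\partial S$, and the points of $\partial A\cap S$ that it contains.

By hypothesis, the connected double cover of $Z$ has a section over $Z\setminus W$. Let $R_0$ be the union of the tiles across which this section jumps. A generic loop in $Z$ crosses $R_0$ an odd number of times exactly when it is nonzero in $H_1(Z;\mathbb Z/2)$.

In particular, an even number of sheets of $R_0$ meet along each edge. In each graph listed in (6), a nonempty subgraph with all valences even is a single circle. Since $\partial Z$ is in general position, $R_0$ is therefore a properly embedded surface.

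Choose a component $R$ of $R_0$ that has odd intersection number with the core of $Z$. Then
$$[\partial R]=\mathbf m\quad\text{in }H_1(\partial Z;\mathbb Z/2).\tag{7}$$

**Step 2: tiles and regions.** No tile $\tau$ of $R$ lies in a trivial disk. Such a tile would miss the boundary of its facet, so $R=\tau$ would be planar. By (7), its oriented boundary would be an odd multiple of $\mathbf m$, and so would have nonzero intersection number with $h$. But all arcs of $\partial\tau\cap A$ would be trivial, hence not spanning, so that intersection number would be zero.

It follows that each tile $\tau$ of $R$ is obtained from a region $\hat\tau$ by removing the maximal trivial disks in $\hat\tau$. Distinct tiles give distinct regions. Removing a trivial disk raises the index by $1$ for a circle, and by $\frac12$ for an arc.

Let $t_c$ and $t_a$ be the total numbers of trivial circles and trivial arcs in the boundaries of the tiles of $R$. Lemma 6 gives
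$$\sum_{\tau\subset R}\iota(\tau)-t_c-\tfrac12t_a=\sum_{\tau\subset R}\iota(\hat\tau)\le|\beta\cap W|+Cf.\tag{8}$$

**Step 3: Gauss–Bonnet.** Give the tiles metrics with geodesic sides and right-angled corners, compatible along common sides. Each tile $\tau$ then has total curvature $-2\pi\iota(\tau)$.

Where $\partial R$ crosses the boundary of a facet, two right angles fit together to form a straight angle. So the corners of $R$ are exactly the $2k$ points of $\partial R\cap\partial A$, where $k$ is the number of arcs of $\partial R\cap A$. Interior cone points occur only at corners of facets. There are at most $4f$ of them, each of angle at most $6\pi$. Gauss–Bonnet gives
$$\tfrac12k-\chi(R)\le\sum_{\tau\subset R}\iota(\tau)+8f.\tag{9}$$

Let $u$ be the number of spanning arcs of $\partial R\cap A$. Let $\bar\chi$ be $\chi(R)$ plus the number of components of $\partial R$ that bound disks in $\partial Z$. Each trivial arc counted by $t_a$ is a whole nonspanning component of $\partial R\cap A$. Each trivial circle counted by $t_c$ is a whole component of $\partial R$ that bounds a disk in $A$. Thus $u\le k-t_a$ and $\bar\chi\ge\chi(R)+t_c$. By (8) and (9),
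$$\tfrac12u-\bar\chi\le|\beta\cap W|+Cf.\tag{10}$$

**Step 4: the slope.** By (7), the components of $\partial R$ that do not bound disks in $\partial Z$ form an odd number of parallel curves. Their class is $\pm(a\mathbf l+b\mathbf m)$ with $b$ odd. Only spanning arcs contribute to intersection numbers with $h$, so
$$|ap-bq|\le u.$$

Attach an outer collar to $Z$. In it, cap off the other components of $\partial R$ by disjoint disks. Then join all but one of the parallel curves in adjacent pairs by annuli. The result is a connected embedded surface with one boundary curve and Euler characteristic $\bar\chi$. By Lemma 8, $|a/b|\le2(1-\bar\chi)$. Therefore
$$q\le\frac{|ap-bq|}{|b|}+p\Big|\frac ab\Big|\le u+2p(1-\bar\chi)\le2p\big(1+\tfrac12u-\bar\chi\big).$$
Now apply (10). ∎

## 6. Proof of Theorem 3(b)

Call a box *essential* if its interior contains an essential loop.

**Lemma 9.** No box of level $M$ is essential.

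*Proof.* Suppose $\ell$ is an essential loop in such a box. By (5), it is conjugate in $G$ to the $k$-th power of a meridian, for some $k$. By (1), $k=\pm[\ell]\,pw\ne0$. So $\rho(\ell)$ has infinite order. But loops in $Z$ have images of finite order. ∎

The next lemma uses distortion in a way that conformal length does not allow.

**Lemma 10.** Let $Q$ be an essential box. Then there is a loop $\lambda\subset X$, nonzero in $H_1(X)$, that consists of a path in $Q$ and an arc $\alpha\subset\beta$ with
$$\operatorname{len}\alpha\le\frac{2D\operatorname{diam}Q}{pw-1}.$$

*Proof.* Take an embedded essential loop in $\operatorname{int}Z\cap\operatorname{int}Q$. It bounds a Seifert surface in $Q$, which we make transverse to $\partial X$. By (1), this surface has nonzero intersection number with the core of $X$. So some component $\Sigma$ of its intersection with $X$ is nonseparating in $X$. Since $\Sigma$ is connected, intersection with $\Sigma$ maps $H_1(X)=\mathbb Z$ onto $\mathbb Z$, and is thus an isomorphism.

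The infinite cyclic cover of $X$ is therefore a chain of copies of $X$ cut along $\Sigma$. Consecutive copies are separated by lifts $\Sigma_i$ of $\Sigma$, for $i\in\mathbb Z$.

Put $n=pw\ge2$. Parametrize $\beta$ by arclength on $[0,L]$, starting at a point of $\Sigma$. It lifts to a path from $\Sigma_0$ to $\Sigma_n$. Let $t_i$ be the first time this path meets $\Sigma_i$, so that $0=t_0<\dots<t_n\le L$. Each arc $\beta[t_{i-1},t_i]$, closed up by a path in $\Sigma\subset Q$, generates $H_1(X)$.

Put $d=D\operatorname{diam}Q$. All the points $\beta(t_i)$ lie in $Q$, so every $t_i$ lies in $[0,d]\cup[L-d,L]$. At most one of the $n$ intervals $[t_{i-1},t_i]$ is not contained in this set. Hence one of them has length at most $2d/(n-1)$. ∎

**Choice of a loop.** Suppose some box of level at least $10$ is essential. Let $j_1$ be the largest level of an essential box, and apply Lemma 10 to an essential box of that level. Lemma 9 gives $j_1<M$. If no box of level at least $10$ is essential, put $j_1=10$ and $\lambda=\alpha=\beta$.

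In both cases:

- no box of level $j_1+1$ is essential;
- $\lambda$ is nonzero in $H_1(X)$ and lies within distance $6s_{j_1}$ of $\alpha$;
- $\operatorname{len}\alpha\le(1+24D/p)\,s_{j_1}$.

Let $j_0$ be the largest integer in $[10,j_1]$ with $s_{j_0}\ge\operatorname{len}\alpha$. It exists because $\operatorname{len}\beta=s_{10}$. Then
$$j_1-j_0+1\le C\log(2+D/p).\tag{11}$$
The loop $\lambda$ lies in a closed round ball $B$ of radius $7s_{j_0}$ centred on $\alpha$.

**Construction of $W$.** Call a box *active* if either

- it has level $j_0$ and meets $B$, or
- it has level $j\in(j_0,j_1]$ and meets $\lambda$.

Let $\Omega$ be the union of the active boxes of level $j_0$. There are at most $C$ of these, and $B\subset\Omega\subset\operatorname{int}Q_0$. A *leaf* is an inactive child of an active box. The leaves partition $\Omega$. Let $W$ be the union of their boundaries.

We claim that $W$ meets every essential loop. A loop missing $W$ lies outside $\Omega$ or in the interior of a leaf. If it lies outside $\Omega$, or in a leaf disjoint from $\lambda$, then its linking number with $\lambda$ is zero. By (1) it is not essential. Every remaining leaf has level $j_1+1$, and so is not essential. This proves the claim.

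Next we divide $W$ into facets. Regard the leaves and the closure of $S^3\setminus\Omega$ as *cells*, and assign level $j_0$ to the last cell. Suppose two cells $b,b'$ share a two-dimensional piece of boundary, and that the level $j$ of $b$ is at least that of $b'$. Then $b'\cap Q_0$ is a union of level-$j$ boxes. So the shared piece is a union of level-$j$ facets of the leaf $b$.

These facets cover $W$. Near a relative interior point of one of them, $W$ coincides with that facet. So the relative interior of each is disjoint from the others. Each leaf contributes at most $C$ facets. Hence their number $f$ is at most $C$ times the number of active boxes.

**Counting.** Fix $j\in[j_0,j_1]$. Every active box of level $j$ lies in the $13s_j$-neighbourhood of $\alpha$, and $\operatorname{len}\alpha\le25Ds_j$. Comparing volumes, there are at most $CD$ such boxes.

A point of $\beta$ in this neighbourhood is within arclength $13Ds_j$ of the arc $\alpha$. Therefore
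$$\sum_{Q\text{ active of level }j}\operatorname{len}(\beta\cap Q)\le\operatorname{len}\alpha+26Ds_j\le51Ds_j.$$
By (3), all the cuts that divide these boxes into their children together meet $\beta$ in at most $CD$ points.

The set $W$ consists of these cuts, for $j_0\le j\le j_1$, and the boundaries of the active boxes of level $j_0$. By (4), those boundaries meet $\beta$ in at most $CD$ points. Summing over $j$ and using (11),
$$f+|\beta\cap W|\le CD\log(2+D/p).$$
Proposition 7 now gives $q\le CpD\log(2+D/p)$. This completes the proofs of Theorems 3 and 1. ∎

## 7. Proof of Theorem 2

For $0<r\le1$, put
$$\Phi(\theta,\varphi,r)=\big((2+r\cos\varphi)\cos\theta,\ (2+r\cos\varphi)\sin\theta,\ r\sin\varphi\big).$$
The coordinate $r$ is the distance to the core circle, so it is $1$-Lipschitz. We will let $r$ grow exponentially along a $(p,q)$ curve, and then close up with a radial segment. The other strands will be kept away from that segment.

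**The curve.** Choose a strictly increasing function $g:\mathbb Z\to\mathbb R$ with
$$g(0)=0,\qquad g(k+p)=g(k)+2\pi,\qquad g(1),\dots,g(p-1)\in[\pi/2,3\pi/2].$$
Define $\varphi(u)=g(kq)$ when $|u-k|\le\frac14$ with $k\in\mathbb Z$, and interpolate linearly in between. Then $\varphi(u+p)=\varphi(u)+2\pi q$ and $0\le\varphi'\le8\pi q/p$.

For each $t\in[0,1]$, the function $k\mapsto(1-t)g(k)+tg(k+q)$ is strictly increasing, and increases by $2\pi$ over $p$ steps. Since $p$ and $q$ are coprime, the values $\varphi(u),\dots,\varphi(u+p-1)$ are therefore distinct mod $2\pi$. So $u\mapsto(2\pi u,\varphi(u))$, for $0\le u\le p$, is a simple closed $(p,q)$ curve on the torus.

Put
$$\kappa=\log(2q/p),\qquad N=q/\kappa,\qquad r(u)=e^{\kappa(u/p-1)},\qquad\sigma(u)=\Phi(2\pi u,\varphi(u),r(u)).$$
Since $\kappa\le\log q$, we have $N\ge1$ and $1+\kappa\le CN$.

Let $\gamma$ be the union of $\sigma[0,p]$ and the segment $I=\{\Phi(0,0,v):r(0)\le v\le1\}$. It is a simple closed curve going once around the embedded annulus
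$$\{\Phi(2\pi u,\varphi(u),v):0\le u\le p,\ r(0)\le v\le1\}.$$
So $\gamma$ represents $T_{p,q}$ or its mirror image, which has the same distortion.

**Two points on the spiral.** We have $r\ge p/(2q)$ and $(q/p)r=Nr'$. Hence
$$|\sigma'|\le6\pi+r\varphi'+r'\le64Nr'.$$
The arclength between $\sigma(u)$ and $\sigma(u')$ is therefore at most
$$64N|r(u)-r(u')|\le64N|\sigma(u)-\sigma(u')|.$$

**Two points on $I$.** Here the ratio of arclength to distance is $1$.

**One point on each.** Let $P=\sigma(u)$, $P'=\Phi(0,0,v)\in I$ and $d=|P-P'|$. Then $d\ge|r(u)-v|$, and a direct calculation gives
$$d^2\ge|r(u)e^{i\varphi(u)}-v|^2+8\sin^2(\pi u).\tag{12}$$

Suppose $\frac14\le u\le p-\frac14$. Then either $\operatorname{dist}(u,\mathbb Z)\ge\frac14$ or $\cos\varphi(u)\le0$. In both cases (12) gives $d\ge r(u)$, and hence $v\le2d$. The route from $P$ to $P'$ through $\sigma(0)$ has length at most $64Nr(u)+v\le CNd$.

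Suppose $0\le u\le\frac14$. Then (12) gives $d\ge u$. On this interval $\varphi$ is constant, so $|\sigma'|\le6\pi+\kappa$ and $r'\le\kappa$. The route through $\sigma(0)$ has length at most
$$(6\pi+\kappa)u+v-r(0)\le(6\pi+2\kappa)u+d\le CNd.$$
The case $p-\frac14\le u\le p$ is the same, using $p-u$ and the route through $\sigma(p)$.

Thus $\delta(\gamma)\le CN=Cq/\log(2q/p)$. ∎
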